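# Optimal coresets for ℓ_p regression with p > 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every real $p>2$, every ℓ_p regression problem in $d$ variables has a coreset of $O_p(d^{p/2}/\varepsilon^2)$ weighted rows. For non-even $p$, earlier bounds lose either logarithmic factors or a power of $1/\varepsilon$. We prove a matching lower bound for $\varepsilon\ge d^{-1/2}$. For even $p$ we determine the optimal size for all $d$ and $\varepsilon$, up to constants, and attain it in polynomial time.

## 1. Introduction

Let $A$ have rows $a_1,\dots,a_n$, and let $0<\varepsilon\le 1/2$. An **ε-coreset** is a vector $\lambda\in\mathbb R_{\ge0}^n$ such that
$$\Big|\sum_i\lambda_i|\langle a_i,x\rangle|^p-\|Ax\|_p^p\Big|\le\varepsilon\|Ax\|_p^p\quad\text{for all }x.$$
Its size is the number of nonzero $\lambda_i$. Let $S_p(d,\varepsilon)$ be the least size that suffices for every matrix of rank at most $d$. Given a coreset of $[A\;b]$, any minimizer of the weighted subproblem is a $(1+2\varepsilon)$-approximate minimizer of $\|Ax-b\|_p$ when $p\ge2$, under any constraints on $x$.

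### Previous results

For $p>2$, the main theorem of Dasgupta, Drineas, Harb, Kumar and Mahoney [1] reduces regression to $O_p(d^{p+1}\varepsilon^{-2}\log(1/\varepsilon))$ weighted rows. The best later bounds in growing dimension are as follows.

| Range | Size | Source |
|---|---|---|
| $p>2$ | $d^{p/2}\varepsilon^{-2}\,\mathrm{polylog}(d/\varepsilon)$ | Bourgain–Lindenstrauss–Milman [2] and Ledoux–Talagrand [3]; algorithms in [4, 5] |
| $p>2$, any $\sigma>0$ | $O_{p,\sigma}(d^{p/2}\varepsilon^{-2-\sigma})$ | Pellegrino–Teixeira [6] (2026) |
| even $p$ | $O_p(\min\{d^{p/2}\varepsilon^{-2},d^p\})$ | Schechtman [7], using [8]; Carathéodory's theorem |
| $1\le p\le2$ | $O_p(d\varepsilon^{-2})$ | Batson–Spielman–Srivastava [8], Reis–Rothvoss [9], Dai–Kosov [10] |

Pellegrino and Teixeira leave the optimal dependence on $\varepsilon$ open. To my knowledge, the best lower bounds in growing dimension were $d^{p/2}/\varepsilon$ and $d/\varepsilon^2$, up to logarithms and in suitable ranges [11, 12].

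### New results

**Theorem 1.** For every real $p>2$, $\;S_p(d,\varepsilon)\le C_p\,d^{p/2}/\varepsilon^2$.

**Theorem 2.** For every real $p>2$,
$$S_p(d,\varepsilon)\ge c_p\min\Big\{\frac{d^{p/2}}{\varepsilon^2},\ \frac{d^{(p+1)/2}}{\varepsilon},\ d^p\Big\}.$$

**Theorem 3.** For even $p\ge4$, the bound in Theorem 2 is attained up to a factor $C_p$ by a randomized polynomial-time algorithm.

Thus $S_p(d,\varepsilon)\asymp_p d^{p/2}/\varepsilon^2$ for all $p>2$ and $\varepsilon\ge d^{-1/2}$. Together with [8, 9, 10], Theorem 1 gives size $O_p(d^{\max\{1,p/2\}}/\varepsilon^2)$ for every $p\ge1$. Theorem 3 gains polynomial factors. For example, at $p=4$ and $\varepsilon=1/d$ the size falls from $d^4$ to $d^{7/2}$.

**Scope.** For non-even $p$, Theorem 1 is an existence result, and I do not determine the optimal size when $\varepsilon\ll d^{-1/2}$. Theorem 2 concerns row selection with the uniform guarantee above. It does not concern general linear sketches or the preservation of a single optimum. (Once that optimum is known, Carathéodory's theorem preserves it with $O(d)$ weighted rows.)

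**Method.** A fixed-point argument and a Poisson representation reduce Theorem 1 to a Gaussian width bound for maxima of linear functions. At coarse resolutions we use entropy estimates, based on a decomposition lemma of [6]. Using these at all resolutions would lose a factor $\varepsilon^{-\sigma}$. At fine resolutions we instead approximate the *location* of the maximum, which leaves linear problems.

## 2. Tools

Fix $p>2$. Constants $C,c$ depend only on $p$ and an auxiliary exponent $\gamma\in(0,1)$, unless indicated. We write $|\cdot|$ for the Euclidean norm, $B$ for its unit ball, and $g$ for a standard Gaussian vector.

For $\mathcal V\subset\mathbb R^N$ put $w(\mathcal V)=\mathbb E\sup_{v\in\mathcal V}\langle g,v\rangle$. The same expectation with random signs in place of $g$ is at most $\sqrt{\pi/2}\,w(\mathcal V)$. Let $H(\mathcal V,h)$ be the logarithm of the least number of balls of radius $h\sqrt N$ that cover $\mathcal V$.

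We use the following standard inequalities [3, 13, 14].

- **Sudakov–Fernique.** If two Gaussian processes have equal means and $\mathbb E(X_s-X_t)^2\le\mathbb E(Y_s-Y_t)^2$, then $\mathbb E\sup X\le\mathbb E\sup Y$.
- **Dudley.** For $\mathcal V\subset[0,1]^N$ and $0\le h\le1$, we have $w(\mathcal V)\le ChN+C\sqrt N\int_h^1\sqrt{H(\mathcal V,t)}\,dt$.
- **Dual Sudakov.** For any seminorm, $B$ is covered by $\exp(C(\mathbb E\|g\|/t)^2)$ balls of radius $t$ in that seminorm.
- **Transport.** A random vector with relative entropy $D$ with respect to $g$ can be coupled to $g$ at mean squared distance at most $2D$.

For a bounded random vector $F$, let $w^*(F)$ be the supremum of $\mathbb E\langle g,F\rangle$ over all couplings of $F$ and $g$. This is Fernique's functional.

**Lemma 4.**

(a) Let $g,F,P$ be jointly distributed. Suppose $P$ takes at most $e^H$ values and $F$ lies in a bounded set $\mathcal V_P$ determined by $P$. Then
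$$\mathbb E\langle g,F\rangle\le\mathbb E\,w(\mathcal V_P)+\sqrt{2H\,\mathbb E|F|^2}.$$

(b) The coordinatewise maximum satisfies $w^*(F\vee F')\le w^*(F)+w^*(F')$.

*Proof.* (a) Given $P=\pi$, the law of $g$ has relative entropy at most $\log(1/\Pr[P=\pi])$. The transport inequality gives a standard Gaussian $g'$, independent of $P$, with $\mathbb E|g-g'|^2\le2H$. Write $g=g'+(g-g')$ and apply Cauchy–Schwarz to the second term.

(b) By approximation, assume $(F,F')=(F_\Theta,F'_\Theta)$ with $\Theta$ finitely valued. For a Gaussian process $X$, Kantorovich duality gives
$$\sup_{\text{couplings}}\mathbb EX_\Theta=\inf_{c}\big[\mathbb E\max_\theta(X_\theta-c_\theta)+\mathbb Ec_\Theta\big].$$
The increments of $\langle g,F_\theta\vee F'_\theta\rangle$ are dominated by those of $\langle g,F_\theta\rangle+\langle g',F'_\theta\rangle$, where $g'$ is an independent copy of $g$. Apply Sudakov–Fernique for each $c$. ∎

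We also use the interlaced projection lemma of Pellegrino and Teixeira, in a slightly weakened form.

**Lemma 5** ([6, Lemma 3.1]). Let $V$ have $N$ rows of norm at most $s\le1$. Let $q\ge2$, $\rho\ge1$, $0<u\le s$ and $0<\omega\le1/2$, and let $J\ge1$ be an integer. Put $r=8qJ$ and $P=40J4^J\rho/(\omega^2u)$. Then there are:

- a set $I\subset[N]$ with $|I|\ge(1-\omega)N$;
- vectors $B_j\in\mathbb R^I$, for $j\in I$, with $\|B_j\|_\infty\le1$ and $\|B_j\|_r\le P$;
- a matrix $V^+$ with rows indexed by $I$, each of norm at most $\sqrt3\,s/J$.

They have the following property. If $|y|\le1$ and $\|Vy\|_q\le\rho$, then for some $c$ and $y^+$,
$$\Big\|(Vy)_I-\sum_jc_jB_j-V^+y^+\Big\|_\infty\le 5u/2.$$
Here $c$ has at most $s^2/u^2$ nonzero entries, $\|c\|_1\le1/u$, $|y^+|\le1$ and $\|V^+y^+\|_{2r}\le4P/u$.

## 3. Entropy of maxima

For $\mathbf x=(x_1,\dots,x_k)$ put $\phi_{\mathbf x}(v)=\max\{0,\langle v,x_1\rangle,\dots,\langle v,x_k\rangle\}$. Given $K\subset B$ and $v_1,\dots,v_N\in B$, let
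$$\mathcal M_k(v)=\{(\phi_{\mathbf x}(v_i))_{i\le N}:\mathbf x\in K^k\}.$$

**Lemma 6.** Let $q\ge2$, $\Lambda\ge2$ and $N\le k\Lambda$. Suppose $\sum_i|\langle v_i,x\rangle|^q\le\Lambda$ for all $x\in K$. Then
$$H(\mathcal M_k(v),h)\le C_{q,\gamma}\,kh^{-2}\Lambda^\gamma\qquad(1/\Lambda\le h\le1).$$

*Proof.* Constants in this proof may depend on $q$. We may assume $k\le N$, since $H\le N\log(2/h)$ always holds. It suffices to prove $H(\mathcal M_k(v),C_0u)\le Cku^{-2}\Lambda^\gamma$ for $1/\Lambda\le u<1$ and some $C_0=C_0(\gamma)\ge2$. We then take $u=h/C_0$ and replace $\Lambda$ by $C_0\Lambda$.

*Layers* (as in [6]). Put $J=\lceil2\Lambda^{\gamma/2}\rceil$, $\omega=\Lambda^{-2}$ and $s_\ell=\Lambda^{-\gamma\ell/2}$. Let $L\le\lceil2/\gamma\rceil$ be the least integer with $s_L\le u$.

Apply Lemma 5 with $s=s_\ell$ for $\ell=0,\dots,L-1$. Start with the rows $v_i$ and $\rho=\Lambda$. Each later step uses the preceding $V^+$, with $(2r,4P/u)$ in place of $(q,\rho)$. In step $\ell$ we have $r\le CJ^{\ell+1}$ and $\log P\le CJ$. The last remainder has entries of absolute value at most $u$.

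Set to zero the entries of each $B_j$ of absolute value below $u^2$, which leaves at most $(P/u^2)^r$ nonzero entries. Round the coefficients towards zero to multiples of $u^3$. Each of these changes costs at most $u$ per layer.

We obtain a set $I$ with $|I|\ge(1-L\omega)N$ and dictionaries $\mathcal D_\ell\subset\mathbb R^I$. Each $\mathcal D_\ell$ has at most $3N\Lambda^4$ members, with supports of size at most $\exp(CJ^{\ell+2})$. For $\mathbf x\in K^k$, $j\le k$ and $i\in I$,
$$\Big|\langle v_i,x_j\rangle-\sum_{\ell<L}z_j^\ell(i)\Big|\le\zeta:=(5L+1)u,$$
where $z_j^\ell$ is a sum of at most $s_\ell^2/u^2$ members of $\mathcal D_\ell$.

*Encoding.* Call $j$ *ℓ-active at $i$* if $|\langle v_i,x_j\rangle|>\zeta$ or if $z_j^{\ell'}(i)\ne0$ for some $\ell'\le\ell$. Each $j$ is ℓ-active at no more than $n_\ell=\exp(CJ^{\ell+2})$ rows.

For each $\ell$, give each $j$ an independent uniform colour from a set of $\lceil n_\ell^2/\omega^3\rceil$ colours. The *ℓ-word* of $j$ is the list of its colours at levels $0,\dots,\ell$. Call $i\in I$ *good* if, for every $\ell$, the indices ℓ-active at $i$ have distinct ℓ-words.

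Since $k\le N$, at most $\omega N$ rows have more than $n_\ell/\omega$ ℓ-active indices. Every other row has a collision at level $\ell$ with probability at most $\omega$. So we can fix a colouring for which all but $3L\omega N\le3Lu^2N$ rows are good.

The code of $\mathbf x$ records, for each $\ell$, the multiset of all pairs (a term of $z_j^\ell$, the ℓ-word of $j$). This multiset has at most $t=k\lfloor s_\ell^2/u^2\rfloor\ge k$ items, drawn from a set of size $X\le N\exp(CJ^{\ell+2})$. The logarithm of the number of such multisets is
$$\log\binom{t+X}{t}\le t\log(e+eX/k)\le CtJ^{\ell+2}\le Cku^{-2}J^2.$$
Hence there are at most $\exp(Cku^{-2}\Lambda^\gamma)$ codes.

*Decoding.* Fix a good row $i$. For each ℓ-word $\tau$, the code determines the sum $U_\tau$ of $z_j^\ell(i)$ over all $j$ with that word. If an ℓ-active $j$ has word $\tau$, put $V_\tau=\sum_{\ell'\ge\ell}z_j^{\ell'}(i)$. Otherwise put $V_\tau=0$.

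At the last level $V_\tau=U_\tau$. An index $j$ that is not ℓ-active has $|\sum_{\ell'>\ell}z_j^{\ell'}(i)|\le2\zeta$. So among the one-letter extensions $\tau'$ of $\tau$, only the word of the ℓ-active index can have $|V_{\tau'}|>2\zeta$. It follows that
$$\Big|V_\tau-U_\tau-\max_{\tau'}(V_{\tau'})_++\max_{\tau'}(V_{\tau'})_-\Big|\le2\zeta.$$
By downward induction, the code determines every $V_\tau$ to within $2^{L+1}\zeta$. Finally, $\phi_{\mathbf x}(v_i)$ is within $\zeta$ of the maximum of $(V_\tau)_+$ over 0-words.

Run this decoder at every row and clip its output to $[0,1]$. The Euclidean error is at most $C_0u\sqrt N$. ∎

For random rows, the moment hypothesis is needed only in expectation.

**Lemma 7.** Let $v_1,\dots,v_N$ be independent random vectors in $B$, with $\Lambda\ge2$ and $N\le k\Lambda$. Suppose $\sum_i\mathbb E|\langle v_i,x\rangle|^p\le\Lambda$ for all $x\in K$. Then, with probability at least $1-1/\Lambda$,
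$$H(\mathcal M_k(v),h)\le Ckh^{-2}\Lambda^\gamma\quad\text{for all }1/\Lambda\le h\le1.$$

*Proof.* Put $t=\lceil p/2\rceil$, $\Sigma=\sum_i\mathbb E\,v_i^{\otimes t}(v_i^{\otimes t})^{\mathsf T}$ and $b_i=(\mathrm{Id}+\Sigma)^{-1/2}v_i^{\otimes t}$. Then $|b_i|\le1$ and $\sum_i\mathbb Eb_ib_i^{\mathsf T}\preceq\mathrm{Id}$. By independence, $\mathbb E\sum_j\langle b_i,b_j\rangle^2\le2$.

Let $I=\{i:\sum_j\langle b_i,b_j\rangle^2\le2\Lambda^5\}$. By Markov's inequality, $|I^c|\le N\Lambda^{-4}$ with probability at least $1-1/\Lambda$.

For $x\in K$ put $z=(\mathrm{Id}+\Sigma)^{1/2}x^{\otimes t}$. Then $|z|^2\le2\Lambda$ and $\langle b_i,z\rangle=\langle v_i,x\rangle^t$. For $S=\{i\in I:|\langle v_i,x\rangle|\ge\tau\}$, Cauchy–Schwarz gives
$$\tau^{2t}|S|^2\le|z|^2\sum_{i,j\in S}|\langle b_i,b_j\rangle|\le2\Lambda|S|^{3/2}(2\Lambda^5)^{1/2}.$$
Thus $|S|\le8\Lambda^7\tau^{-4t}$. Integrating over $\tau$ gives $\sum_{i\in I}|\langle v_i,x\rangle|^q\le8q\Lambda^7$ for $q=4t+1$.

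Replacing the rows outside $I$ by zero moves each element of $\mathcal M_k(v)$ by at most $h\sqrt N/2$. Now apply Lemma 6 with parameters $8q\Lambda^7$, $h/2$ and $\gamma/7$. ∎

**Standing assumptions.** From here through Proposition 12, we have $a_1,\dots,a_M\in B$, $W\ge1$, and
$$K=\Big\{x\in B:\sum_{i\le M}|\langle a_i,x\rangle|^p\le W\Big\}.$$

**Lemma 8.** Let $k\ge1$ and $R\ge2$ be integers with $kR^pW\le M$. Put $N=16kR^2$.

(a) $H(\mathcal M_k(a),h)\le Ckh^{-2-\gamma}$ for $0<h\le1$.

(b) For any family of at most $N$ disjoint sets $S_\alpha\subset[M]$,
$$\mathbb E\sup_{\mathbf x\in K^k}\sum_\alpha\phi_{\mathbf x}\Big(\sum_{i\in S_\alpha}g_ia_i\Big)\le CR^{3\gamma}\sqrt{kM}.$$

*Proof.* (a) We use Dudley's subsampling argument. Put $D=C_1kh^{-2-\gamma}$, and suppose that $\lceil e^D\rceil$ elements of $\mathcal M_k(a)$ are pairwise more than $h\sqrt M$ apart. Sample $N'=\lceil16D/h^2\rceil$ rows uniformly and independently. By Chernoff's bound, a given pair is less than $h\sqrt{N'}/2$ apart on the sample with probability at most $e^{-4D}$.

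Lemma 7 applies to the sample with $\Lambda=N'/k\le17C_1h^{-5}$, because $N'W/M\le N'/k$. Use it with exponent $\gamma/5$ and radius $h/5$. For large $C_1$, some sample satisfies its conclusion and keeps all pairs separated. Hence $D\le Ckh^{-2}(17C_1h^{-5})^{\gamma/5}$, which is false for large $C_1$.

(b) Put $b=\lceil M/N\rceil$. Since $M/N\ge W/16$, we have $b\le17M/N$. The function $\phi_{\mathbf x}$ is subadditive, so we may split the sets into exactly $2N$ sets, possibly empty, of size at most $b$.

Let $y_\alpha=b^{-1/2}\sum_{i\in S_\alpha}g_ia_i$. These are independent Gaussian vectors with $\mathbb E|y_\alpha|^2\le1$. For $x\in K$, Jensen's inequality gives
$$\sum_\alpha\mathbb E|\langle y_\alpha,x\rangle|^p\le CW/b\le CN/(kR^p)\le C.$$
By Hölder's inequality, $\sum_\alpha\mathbb E\phi_{\mathbf x}(y_\alpha)\le CN/R$ for each fixed $\mathbf x$.

Put $v_\alpha=R^{-\gamma}y_\alpha\mathbf 1[|y_\alpha|\le R^\gamma]$. The truncation costs at most $\sum_\alpha\mathbb E|y_\alpha|^{1+1/\gamma}/R\le CN/R$. Symmetrization now yields
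$$\mathbb E\sup_{\mathbf x}\sum_\alpha\phi_{\mathbf x}(y_\alpha)\le CN/R+CR^\gamma\,\mathbb E\,w(\mathcal M_k(v)).$$
Lemma 7 with $\Lambda=CR^2$, together with Dudley's inequality, gives
$$\mathbb E\,w(\mathcal M_k(v))\le CN/\Lambda+C\sqrt{Nk}\,\Lambda^{\gamma/2}\log\Lambda\le CR^{2\gamma}\sqrt{Nk}.$$
The term $CN/\Lambda$ also covers the failure event of Lemma 7. Since $N/R=4\sqrt{Nk}$, multiplying by $\sqrt b$ finishes the proof. ∎

## 4. The width at one scale

**Lemma 9.** For each integer $R\ge2$ there are sets $\mathcal N(i)\subset[M]$, with $i\in\mathcal N(i)$ and $|\mathcal N(i)|\le e^{CR^2}W$, having the following property. Suppose that $x\in K$, that $\langle a_{i_l},x\rangle\ge1/R$ for $l\le L$, and that $i_{l'}\notin\mathcal N(i_l)$ whenever $l<l'$. Then $L\le16R^2$.

*Proof.* Put $\theta=1/(8R^2)$ and $D=\lceil(2Re^{16R^2})^pW\rceil$. Starting from $a_i^0=a_i$, perform $2\theta^{-2}$ rounds.

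In round $m$, call $i$ *heavy* if at least $D$ indices $j$ satisfy $\langle a_i^m,a_j^m\rangle\ge\theta$. In that case let $z$ be the average of $D$ such vectors $a_j^m$, and set $a_i^{m+1}=a_i^m-\theta z$. Otherwise set $a_i^{m+1}=a_i^m$.

A heavy step reduces the squared norm by at least $\theta^2$. So all vectors stay in $B$, and each $i$ is heavy in at most half of the rounds. Let $\mathcal N(i)$ consist of $i$ and all $j$ such that $\langle a_i^m,a_j^m\rangle\ge\theta$ in some round in which $i$ is not heavy. Then $|\mathcal N(i)|\le1+2\theta^{-2}D$, as required.

Put $\tau=(W/D)^{1/p}$ and $e_m=\max_i\sup_{x\in K}|\langle a_i^m-a_i,x\rangle|$. The average of $|\langle a_j,x\rangle|$ over any $D$ indices is at most $\tau$. Hence $e_{m+1}\le e_m+\theta(e_m+\tau)$, and so $e_m\le e^{2/\theta}\tau\le1/(2R)$.

In some round $m$, a number $L'\ge L/2$ of the indices $i_l$ are not heavy. The sum $z$ of their vectors $a_{i_l}^m$ satisfies
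$$(L'/(2R))^2\le\langle z,x\rangle^2\le|z|^2\le L'+\theta L'^2.$$
Thus $L'\le8R^2$. ∎

For a finite family of vectors $T=(T_j)$, define $f_T\in\mathbb R^M$ by
$$f_T(i)=\max\big\{0,\ \max_j\langle a_i,T_j\rangle-1\big\}.$$

**Proposition 10.** Let $k\ge1$ and $R\ge2$ be integers with $kR^pW\le M$. Let $(x_1,\dots,x_k)$ be any random element of $K^k$. Let $r_1,\dots,r_k$ be independent of it and of each other, with density proportional to $r^{-p-1}$ on $[R/2,R]$. Then for $T_j=r_jx_j$,
$$w^*(f_T)\le CR^{1+5\gamma}\sqrt{kM}.$$

*Proof.* Fix a coupling of $T$ and $g$. Put $\ell_0=0$ and $\ell_j(i)=\langle a_i,T_j\rangle-1$, so that $f:=f_T=\max_{j\ge0}\ell_j$. For $m\ge0$ set
$$N=16kR^2,\qquad\delta_m=2^{-m}R^{-6},\qquad\eta_m=\delta_m^3/R^2,\qquad s_m=\lceil N/\eta_m\rceil.$$

*Step 1: ties are rare.* Call row $i$ an *$m$-tie* if the two largest of $\ell_0(i),\dots,\ell_k(i)$ differ by at most $4\delta_m$. Then for some $j\ge1$, the value $\ell_j(i)$ is within $4\delta_m$ of the maximum of the others. This forces $\langle a_i,x_j\rangle\ge1/(2R)$.

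Given the $x_j$, at most $k(2R)^pW\le2^pM$ pairs $(i,j)$ satisfy this last inequality. For each such pair, $\ell_j(i)$ has density at most $C$ conditionally on the other radii. So the expected number of $m$-ties is at most $C\delta_mM$.

*Step 2: anchors.* Draw uniform rows $\xi_1,\xi_2,\ldots\in[M]$, independently of each other and of $(g,T)$. For each $j\ge1$, scan $s=1,2,\dots$. Declare $(s,j)$ an *anchor* if $\ell_j(\xi_s)>0$ and $\xi_s\notin\mathcal N(\xi_{s'})$ for every earlier anchor $(s',j)$. We say that this anchor *covers* the rows in $\mathcal N(\xi_s)$. By Lemma 9, each $j$ has at most $16R^2$ anchors.

Let $U_j(s)$ be the set of rows with $\ell_j(i)>0$ that are not covered by anchors of $j$ up to time $s$. These sets decrease with $s$. The pair $(s+1,j)$ is an anchor with conditional probability $|U_j(s)|/M$. Hence $s\,\mathbb E|U_j(s)|\le16R^2M$, and
$$\sum_j\mathbb E|U_j(s_m)|\le\eta_mM.$$

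Number the anchors lexicographically as $(s(\alpha),j(\alpha))$ for $\alpha=1,2,\dots$. There are at most $N$ of them. The *level-$m$ anchors* are those with $s(\alpha)\le s_m$, and they form an initial segment. At every level add a dummy anchor $\alpha=0$, which covers all rows and has $j(0)=0$.

*Step 3: patterns.* For a set $\mathcal N=\mathcal N(i)$, consider the seminorm
$$\|z\|=\Big(|\mathcal N|^{-1}\sum_{i'\in\mathcal N}|\langle a_{i'},z\rangle|^r\Big)^{1/r},\qquad r=CR^2\log(1/\delta_m).$$
Its Gaussian mean is at most $\sqrt r$. By dual Sudakov, $RB$ has a $(\delta_m/e)$-net whose size has logarithm at most $CR^4\delta_m^{-2}\log(1/\delta_m)$. Fix such a net for each $i$ and $m$.

For each level-$m$ anchor $\alpha\ge1$, approximate $T_{j(\alpha)}$ by a point $\hat T_{\alpha,m}$ of the net for $\mathcal N(\xi_{s(\alpha)})$. The anchor's *estimate* at row $i$ is $\langle a_i,\hat T_{\alpha,m}\rangle-1$, and the dummy's estimate is $0$. By Markov's inequality, the number of covered rows at which an anchor's estimate errs by more than $\delta_m$ is at most
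$$e^{-r}|\mathcal N|\le\eta_mW/16\le\eta_mM/N.$$

The *pattern* $P_m$ is the list of pairs $(s(\alpha),\hat T_{\alpha,m})$ over the level-$m$ anchors. It does not record the labels $j(\alpha)$. The times $s(\alpha)$ are nondecreasing, so there are at most $\binom{N+s_m}{N}$ choices for them. Given $\xi$, the pattern therefore takes at most $e^{H_m}$ values, where
$$H_m\le CkR^6\delta_m^{-2}\log(1/\delta_m).$$

*Step 4: locating the maximum.* Among the level-$m$ anchors covering $i$, let $\pi_m(i)$ be the first whose estimate is within $2\delta_m$ of the largest estimate. The map $\pi_m$ is determined by $P_m$ and $\xi$. Put $f^m(i)=\ell_{j(\pi_m(i))}(i)$.

Call $i$ *exceptional* at level $m$ if it lies in some $U_j(s_m)$, or if some level-$m$ anchor covering it errs there by more than $\delta_m$. The expected number of exceptional rows is at most $2\eta_mM$. At these rows $|f^m(i)-f(i)|\le2R$.

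At any other row, some covering anchor has true value $f(i)$, so $|f^m(i)-f(i)|\le4\delta_m$. Suppose moreover that the row is not an $m$-tie. Then the eligible anchors are exactly the covering anchors of the unique maximizing index. So $f^m(i)=f(i)$, and $\pi_m(i)$ is the first anchor of that index that covers $i$, which does not depend on $m$.

With $Z_m=\{i:\pi_m(i)\ne\pi_{m+1}(i)\}$, Step 1 now gives
$$\mathbb E|f^m-f|^2\le C\delta_m^3M,\qquad\mathbb E|Z_m|\le C\delta_mM.\tag{1}$$

*Step 5: fine resolutions.* Fix $\xi$ and $(P_m,P_{m+1})$. Up to a fixed translation, $f^{m+1}-f^m$ has the form
$$i\mapsto\mathbf 1_{Z_m}(i)\,\langle a_i,\,T'_{\pi_{m+1}(i)}-T'_{\pi_m(i)}\rangle,\qquad T'_0=0,\quad|T'_\alpha|\le R.$$
Since $\mathbb E|\sum_{i\in S}g_ia_i|\le\sqrt{|S|}$, Cauchy–Schwarz shows that the set of such vectors has width at most $2R\sqrt{N|Z_m|}$.

Apply Lemma 4(a) conditionally on $\xi$, and then use Jensen's inequality and (1):
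$$\mathbb E\langle g,f^{m+1}-f^m\rangle\le CR^2\sqrt{kM\delta_m}+C\sqrt{(H_m+H_{m+1})\delta_m^3M}\le CR^3\sqrt{kM\delta_m\log(1/\delta_m)}.$$
By (1), $f^m\to f$ in $L_2$. Summing over $m$ gives $\mathbb E\langle g,f-f^0\rangle\le CR\sqrt{kM}$.

*Step 6: coarse resolutions.* Put $h=R^{-10}$, and let $\mathcal C$ be a maximal $h\sqrt M$-separated subset of $\mathcal M_k(a)$. By Lemma 8(a) and Dudley's inequality,
$$\log|\mathcal C|\le Ckh^{-2-\gamma},\qquad w(\mathcal C)\le Ch^{-\gamma/2}\sqrt{kM}.$$
Since $T_j/R\in K$, there is $v\in\mathcal C$ such that $\hat f=(Rv-1)_+$ satisfies $|f-\hat f|^2\le R^2h^2M=\delta_0^3M$. Sudakov–Fernique gives
$$\mathbb E\langle g,\hat f\rangle\le R\,w(\mathcal C)\le CR^{1+5\gamma}\sqrt{kM}.$$

Fix $\xi$ and $(P_0,\hat f)$. Lemma 8(b), applied to the sets $\pi_0^{-1}(\alpha)$ with $\alpha\ge1$, shows that $f^0-\hat f$ lies in a set of width at most $CR^{1+3\gamma}\sqrt{kM}$. By Lemma 4(a) and (1),
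$$\mathbb E\langle g,f^0-\hat f\rangle\le CR^{1+3\gamma}\sqrt{kM}+C\sqrt{(H_0+kh^{-2-\gamma})\delta_0^3M}\le CR^{1+5\gamma}\sqrt{kM}.$$
Adding the bounds for $\hat f$, $f^0-\hat f$ and $f-f^0$ proves the proposition. ∎

## 5. Proof of Theorem 1

Fix $\gamma$ so that $1+5\gamma<p/2$. Put
$$\kappa=\frac M{4W},\qquad Y=\kappa\cdot\mathrm{conv}\{(|\langle a_i,x\rangle|^p)_{i\le M}:x\in K\}.$$
The set $Y$ is compact and convex, and it contains $0$. Scalar functions act on vectors coordinatewise.

**Proposition 11.** $w(\{\min(y,2):y\in Y\})\le C\sqrt{\kappa M}$.

*Proof.* Let $G(y)=\int_1^\infty(1-e^{-ys^{-p}})\,ds$. This function is increasing, and $G'\ge e^{-2}/(p-1)$ on $[0,2]$. By Sudakov–Fernique it suffices to bound $w(G(Y))$. For this it suffices to bound $\mathbb E\langle g,G(y)\rangle$ whenever $y=y(g)\in Y$ is finitely valued.

We use the classical max-stable representation of the $L_p$ norm. Write $y_i=\kappa\int|\langle a_i,x\rangle|^p\,d\mu_g(x)$, where $\mu_g$ is a symmetric probability measure on $K$. Let $(r_j)$ be a Poisson process on $[1,\infty)$ with intensity $2\kappa p\,r^{-p-1}dr$, independent of $g$. Given $g$ and the radii, draw the $x_j$ independently from $\mu_g$, and put $T_j=r_jx_j$.

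Given $g$, and for $s\ge1$, the number of $j$ with $\langle a_i,T_j\rangle>s$ is Poisson with mean $y_is^{-p}$. Hence $\mathbb E[f_T\mid g]=G(y)$, and we must bound $\mathbb E\langle g,f_T\rangle$.

For $R=2,4,8,\dots$, let $n_R$ be the number of radii in $[R/2,R)$. Then $\mathbb En_R\le C\kappa R^{-p}$. Condition on these counts, which are independent of $g$. We split the points into groups and add the groups' values of $w^*$, as Lemma 4(b) permits.

- If $\kappa R^{-p}\le1$, use groups of one point. Each has $w^*\le R\sqrt M$ by Sudakov–Fernique. The expected contribution is at most $C\kappa R^{1-p}\sqrt M\le CR^{1-p/2}\sqrt{\kappa M}$.
- Otherwise, list the points of the block in random order and form groups of at most $k=\lceil\kappa R^{-p}\rceil$ points. The expected number of groups is at most $C$, and $kR^pW\le M$. By Proposition 10, the expected contribution is at most $CR^{1+5\gamma-p/2}\sqrt{\kappa M}$.

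The sum over $R$ converges. ∎

**Proposition 12.** There is $\chi\in[-1,1]^M$, with at least $M/2$ entries equal to $\pm1$, such that
$$\Big|\sum_i\chi_i|\langle a_i,x\rangle|^p\Big|\le C\sqrt W\quad\text{for all }x\in K.$$

*Proof.* Put $\theta(s)=\min\{1,(2-s)_+\}$ and $\Psi(y,y')=\theta(y+y')(y-y')$. For $y,y'\ge0$, this is a Lipschitz function of $(\min(y,2),\min(y',2))$. By Sudakov–Fernique and Proposition 11, $w(\Psi(Y\times Y))\le C\sqrt{\kappa M}$. So some $\sigma\in\{\pm1\}^M$ satisfies
$$\langle\sigma,\Psi(y,y')\rangle\le C\sqrt{\kappa M}\quad\text{for all }y,y'\in Y.$$

Define $\chi_i(y,y')=\sigma_i\theta(y_i+y_i')$. Consider the continuous map that sends $(y,y')$ to the Euclidean projection of $(y+\chi,\,y'-\chi)$ onto $Y\times Y$. By Brouwer's theorem it has a fixed point $(y,y')$. At that point, the projection inequality gives, for all $z,z'\in Y$,
$$\langle\chi,z-z'\rangle\le\langle\chi,y-y'\rangle=\langle\sigma,\Psi(y,y')\rangle\le C\sqrt{\kappa M}.$$
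Take $z=0$ or $z'=0$ and divide by $\kappa$ to get the stated bound.

Finally, $\sum_i(y_i+y_i')\le2\kappa W=M/2$. So at least $M/2$ indices have $y_i+y_i'\le1$, and at these indices $\chi_i=\sigma_i$. ∎

**Halving.** We finish with the usual iteration, as in [6, 9]. Suppose $A$ has $n\ge2d^{p/2}$ nonzero rows and rank $d'\le d$. Work in the row space. By Lewis's theorem [15], after a linear change of variables,
$$\sum_i|a_i|^p=\frac n2,\qquad\sum_i|a_i|^{p-2}a_ia_i^{\mathsf T}=\frac n{2d'}\,\mathrm{Id}.$$
Jensen's inequality, with weights proportional to $|a_i|^p$, gives
$$\|Ax\|_p^p\ge W|x|^p,\qquad W=\frac{n}{2d^{p/2}}.\tag{2}$$

At least $n/2$ rows have norm at most $1$. Apply Proposition 12 to these rows, and put $\chi_i=0$ on the others. After replacing $\chi$ by $-\chi$ if necessary, at least $n/8$ entries equal $-1$.

By (2), every $x$ with $\|Ax\|_p^p=W$ lies in $K$. By homogeneity, the weights $1+\chi_i$ form a coreset of size at most $7n/8$ and error at most $C/\sqrt W\le C'\sqrt{d^{p/2}/n}$.

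Absorb the weights into the rows, and repeat while the number of rows exceeds $n_*=C_1d^{p/2}/\varepsilon^2$. The row counts decrease geometrically, so the errors sum to at most $C\sqrt{d^{p/2}/n_*}$. For large $C_1$ this is at most $\varepsilon/2$, and the compounded error is at most $\varepsilon$. This proves Theorem 1. ∎

## 6. Proof of Theorem 2

First, $S_p(d,\varepsilon)\ge cd^{p/2}$ by a classical argument. Take the rows $\{\pm1\}^d$, each with weight $2^{-d}$. Testing $x=e_1$ shows that a coreset has total weight at least $1/2$. Testing $x=a_i$ and using Khintchine's inequality shows that each weight is at most $Cd^{-p/2}$.

We may therefore assume that $d$ is large and $\varepsilon$ is small. We may also work in dimension $2d$. The proof is a packing argument, in the tradition of [11, 12].

**Claim.** There are constants $c_0,c_1,c_2>0$ with the following property. Let $m\ge d^{p/2}$ and $1\le s\le d/4$ be integers with $N:=ms\le c_0d^p$. If $\varepsilon\le c_2\sqrt s\,d^{p/2}/N$, then $S_p(2d,\varepsilon)\ge c_1N$.

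To deduce the theorem, take
$$s=\big\lfloor\min\{d/4,\ c_2^2/(4\varepsilon^2)\}\big\rfloor,\qquad m=\big\lfloor\min\{c_2d^{p/2}/(\varepsilon\sqrt s),\ c_0d^p/s\}\big\rfloor.$$
Because $p>2$, we have $m\ge d^{p/2}$ for large $d$. The product $ms$ has the order stated in Theorem 2. It remains to prove the Claim.

*The rows.* For each $l\le m$, independently choose a uniform unit vector $u_l\in\mathbb R^d$ and a uniform orthonormal system $y_{l1},\dots,y_{ls}\in\mathbb R^d$. The rows are $a_{li}=(u_l,y_{li})$. Let $Q$ be the $N\times d$ matrix with rows $y_{li}$.

For a Gaussian $N\times d$ matrix $\Gamma$ and $q\ge2$, Chevet's inequality [3] gives $\mathbb E\|\Gamma\|_{2\to q}\le C_q(\sqrt d+N^{1/q})$. Realize each $s\times d$ block of $Q$ as the polar factor of the corresponding block of $\Gamma$. By rotational invariance, $\mathbb E[\Gamma\mid Q]=\nu Q$, where $\nu$ is the expected average singular value of a block. The standard bound on the least singular value gives $\nu\ge\sqrt d-\sqrt s\ge\sqrt d/2$. By Jensen's inequality,
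$$\mathbb E\|Q\|_{2\to q}\le C_q(1+N^{1/q}/\sqrt d).$$

Also $\mathbb E|\langle u_l,u_j\rangle|^q\le C_qd^{-q/2}$ for $l\ne j$. Put $\rho_j=(s\sum_{l\ne j}|\langle u_l,u_j\rangle|^{2p})^{1/(2p)}$. By Markov's inequality we can fix the rows so that
$$\|Q\|_{2\to p}^p+\frac sm\sum_{j,l}|\langle u_l,u_j\rangle|^p\le CNd^{-p/2},\qquad\|Q\|_{2\to2p}\le C,\qquad\frac1m\sum_j\rho_j^{2p}\le Cc_0.\tag{3}$$
The constants here do not depend on $c_0\le1$.

*The tests.* For $\sigma\in\mathbb R^N$ let $F_\sigma(x)=\sum_{l,i}\sigma_{li}|\langle a_{li},x\rangle|^p$. Let $\mathcal Z_j$ be the set of the $2^s$ unit vectors $s^{-1/2}\sum_i\pm y_{ji}$. Define a seminorm by
$$\|\sigma\|_*=\frac1m\sum_j\max_{z\in\mathcal Z_j}|F_\sigma(u_j,z)-F_\sigma(u_j,-z)|.$$

Put $\psi(\alpha,t)=|\alpha+t|^p-|\alpha-t|^p$ and $\Delta=s\,\psi(1,s^{-1/2})\ge2\sqrt s$. The difference inside the maximum equals $\sum_{l,i}\sigma_{li}\psi(\langle u_l,u_j\rangle,\langle y_{li},z\rangle)$. The terms with $l=j$ have maximum exactly $(\Delta/s)\sum_i|\sigma_{ji}|$. Therefore
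$$\big|\,\|\sigma\|_*-\Delta\|\sigma\|_1/N\,\big|\le X(\sigma),\tag{4}$$
where $X$ is the seminorm defined in the same way from the terms with $l\ne j$.

We have $|\psi(\alpha,t)|\le2p|\alpha|(|\alpha|+|t|)^{p-1}$. By Hölder's inequality and (3), the coefficients with $l\ne j$ have Euclidean norm at most $C\rho_j(1+\rho_j)^{p-1}$. For uniform random signs $\sigma$, the subgaussian maximal inequality over the $2^s$ tests gives
$$\mathbb EX(\sigma)\le Cc_0^{1/(2p)}\sqrt s\le\Delta/32,$$
once $c_0$ is small enough.

*Counting.* At least half of all sign vectors have $X(\sigma)\le\Delta/16$. A Hamming ball of radius $N/4$ has measure at most $e^{-N/8}$. So among these vectors we can choose a set $\mathcal S$ of at least $e^{N/8}/2$ with pairwise Hamming distance at least $N/4$. By (4), distinct $\sigma,\sigma'\in\mathcal S$ satisfy
$$\|\sigma\|_*\le17\Delta/16,\qquad\|\sigma-\sigma'\|_*\ge3\Delta/8.$$

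Let $A_\sigma$ consist of the rows with $\sigma_{li}=1$. Suppose that every $A_\sigma$ has an ε-coreset $\lambda^\sigma\in\mathbb R^N$ of size at most $t\le N$. Then $|F_{2\lambda^\sigma-\mathbf 1-\sigma}|\le2\varepsilon F_{\mathbf 1}$ pointwise. By (3), for small enough $c_2$,
$$\|2\lambda^\sigma-\mathbf 1-\sigma\|_*\le C\varepsilon Nd^{-p/2}\le\Delta/16.$$

So the points $2\lambda^\sigma$ have pairwise distances between $\Delta/4$ and $9\Delta/4$. They lie in $\binom Nt$ coordinate subspaces of dimension $t$. By the volume bound, each subspace contains at most $19^t$ of them. Thus $\binom Nt19^t\ge e^{N/8}/2$, which forces $t\ge c_1N$. ∎

## 7. Proof of Theorem 3

Let $p$ be even. Two of the three bounds are known. Since $|\langle a,x\rangle|^p=\langle a^{\otimes p/2},x^{\otimes p/2}\rangle^2$, the algorithm of [8] gives size $O(d^{p/2}/\varepsilon^2)$, as observed in [7]. Carathéodory elimination on the tensors $a_i^{\otimes p}$ gives an exact coreset of size at most $d^p$. It remains to attain size $Cd^{(p+1)/2}/\varepsilon$.

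We use the Gram–Schmidt walk [16]. Given vectors $b_i$ with $|b_i|\le1$, it finds in polynomial time random signs $\chi_i$ such that $\langle\sum_i\chi_ib_i,z\rangle$ is $O(1)$-subgaussian for every unit vector $z$. Vector balancing of this kind was used for additive-error coresets by Phillips–Tai and by Karnin–Liberty.

In the halving step of Section 5, apply the walk to $b_i=a_i^{\otimes p}$ for the rows with $|a_i|\le1$. Put $Z=\sum_i\chi_ia_i^{\otimes p}$. The norm of $Z$ as a $p$-linear form is at most twice its maximum over $p$-tuples from a $1/(2p)$-net of the sphere. There are at most $(5p)^{pd}$ such tuples, so
$$\mathbb E\sup_{|x|\le1}\Big|\sum_i\chi_i\langle a_i,x\rangle^p\Big|\le C\sqrt d.$$

By (2), the weights $1+\chi_i$ have expected relative error at most $C\sqrt d/W\le C'd^{(p+1)/2}/n$. After a global change of sign if necessary, they remove at least $n/4$ rows.

Repeat while the number of rows exceeds $C_1d^{(p+1)/2}/\varepsilon$. The row counts decrease geometrically, so for large $C_1$ the expected sum of the errors is at most $\varepsilon/20$. By Markov's inequality, the output is an ε-coreset with probability at least $0.9$.

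A constant-factor approximation to the Lewis position can be computed in polynomial time [4], and it changes (2) only by a constant. So for fixed $p$ the whole procedure runs in polynomial time. ∎
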